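# Stable log-log blow-up for the mass-critical NLS in every dimension and for every vortex spin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the focusing mass-critical nonlinear Schrödinger equation has an open set of $H^1$ data that blow up with the ground state profile and the sharp log-log law, in every dimension and without symmetry. We prove the same for planar vortex solitons of every spin $m$, within the spin-$m$ class. The proof uses neither numerical input nor the Merle–Raphaël Spectral Property, which we show to be false in high dimensions.

## 1. Introduction

Consider
$$iu_t+\Delta u+f(u)=0,\qquad f(u)=|u|^{p-1}u,\quad p=1+\tfrac4d,\quad x\in\mathbb R^d. \tag{1.1}$$
The flow conserves the momentum, the mass $M(u)=\int|u|^2$, and the energy $E(u)=\int|\nabla u|^2-\frac d{d+2}\int|u|^{p+1}$. We treat two settings together.

* **(G)** $d\ge1$, $m=0$, and $X=H^1(\mathbb R^d)$.
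* **(V)** $d=2$, $m\ge1$, and $X$ consists of the $H^1$ functions of the form $e^{im\vartheta}h(r)$.

Let $Q=e^{im\vartheta}R(r)$, with $R>0$, be the optimizer of the Gagliardo–Nirenberg inequality in $X$, normalized by $\Delta Q-Q+f(Q)=0$. It is the ground state in (G) and the vortex soliton in (V). We use these classical facts [W, Kw, CGNT, Mi, FG]:

* $E(Q)=0$, and $E(u)\ge0$ for $u\in X$ with $M(u)=M(Q)$.
* $Q$ is smooth. At infinity, $R\sim cr^{-(d-1)/2}e^{-r}$ and $R'=O(R)$.
* In (G), the kernel of $-\Delta+1-pQ^{p-1}$ is spanned by the components of $\nabla Q$.

### Previous results

Perelman [P] constructed log-log solutions for $d=1$. Merle and Raphaël [MR] proved the log-log law for all negative-energy data of mass slightly above $M(Q)$, assuming the positivity of a certain quadratic form, called the *Spectral Property*. They proved this property for $d=1$. It was verified with numerical assistance for $2\le d\le10$, and for radial functions when $d=11,12$ [FMR, YRZ]. It remains a hypothesis in current work; see [MMSZ]. Kwak and Kwon [KK] recently excluded self-similar blow-up for arbitrary mass and proved a sharp, one-sided, time-averaged log-log bound for radial solutions.

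Simpson and Zwiers [SZ] proved log-log collapse of the vortex of spin $m=1$, verifying the Spectral Property numerically. They found that it fails for $m=2,3$. They suggested that the mass concentrated at a point in log-log collapse may be unbounded.

### Results

**Theorem 1.** *In each of the settings (G) and (V) there is $\kappa_0>0$ with the following property. Let $u_0\in X$, put $\alpha=M(u_0)-M(Q)$, and assume*
$$\|u_0-Q\|_{H^1}^2<\kappa_0\,\alpha,\qquad \alpha<\kappa_0. \tag{1.2}$$
*Then the solution blows up at a finite time $T>0$. There are parameters $\lambda(t),\gamma(t),\mathbf x(t)$, a point $x_*$, and $u^*\in L^2$ such that, as $t\to T$,*
$$\lambda(t)^2\sim\frac{2\pi(T-t)}{\log|\log(T-t)|},\qquad \lambda(t)\|\nabla u(t)\|_2\to\|\nabla Q\|_2,\qquad \mathbf x(t)\to x_*,$$
$$u(t)-\frac{e^{i\gamma(t)}}{\lambda(t)^{d/2}}\,Q\Big(\frac{\cdot-\mathbf x(t)}{\lambda(t)}\Big)\to u^*\quad\text{in }L^2 .$$

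The set (1.2) is open in $X$. It contains $Q+\delta h$ for small $\delta>0$ whenever $h\in X$ and $\operatorname{Re}\int h\bar Q>0$. For the opposite sign the mass is below $M(Q)$ and the solution is global.

To my knowledge, Theorem 1 is new for all $d\ge11$, for $d\ge13$ even in the radial class, and for all $m\ge2$. In (V),
$$\|Q\|_\infty^2\le2\int_0^\infty R|R'|\,dr\le\frac{\|\nabla Q\|_2^2}{2\pi m},$$
so $E(Q)=0$ gives $M(Q)\ge4\pi m$. Thus log-log collapse can concentrate arbitrarily large mass at one point.

The theorem cannot be obtained by verifying the Spectral Property.

**Proposition 2.** *The Spectral Property is false for every $d\ge44$.*

There are two limitations. Theorem 1 does not cover every negative-energy datum near $Q$, as [MR] does when the Spectral Property holds. In (V), stability is only claimed within the spin class; see [PW] for instabilities outside it.

### Method

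Write $b\approx-\lambda\lambda_t$. While $b$ stays near a constant $\beta$, we work in an exactly self-similar frame. A virial identity with tunnelling weights shows that a small outgoing flux forces exponential decay in space (Lemma 5.1). This makes a coercive outgoing energy almost monotone for exponentially long times (Proposition 5.2).

On a long interval the flux must be small somewhere. After rescaled time $e^{(1-\delta)\pi/\beta}$, the solution therefore decays almost as fast as $Q$. A Liouville theorem for such rapidly decaying solutions then shows that the remainder has relaxed, even if the linearized operator has internal modes or resonances. After time $e^{(1+\delta)\pi/\beta}$ the solution would decay faster than $Q$, so $b$ must have changed.

The modulation framework is that of [W, MR], and the Liouville strategy goes back to [MM]. The weighted estimates are in the spirit of [FH, EKPV, KK]. The outgoing energy is modelled on radiation-condition estimates [IS].

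### Notation and standard identities

We write $(h,k)=\operatorname{Re}\int h\bar k$, $\Lambda=\frac d2+y\cdot\nabla$, and $\langle y\rangle=(1+|y|^2)^{1/2}$. Set
$$\|h\|_{(\beta)}^2=\int|\nabla h|^2+\langle\beta y\rangle^{-2}|h|^2,\qquad \|h\|_{\rm loc}=\|\langle y\rangle^{-1}h\|_2 .$$
For an interval $J$, $\operatorname{avg}_J$ is the mean over $J$, and $\frac12J$, $\frac14J$ are concentric subintervals. A quantity is $O(\beta^\infty)$ if it is $O(\beta^N)$ for every $N$.

For a smooth odd function $g$, put $\mathbf g=g(r)y/r$ and
$$\mathcal V_g(h)=\int 2g'|\partial_rh|^2+2\frac gr|\nabla_\perp h|^2-\frac12(\Delta\operatorname{div}\mathbf g)|h|^2,\qquad \mathcal N_g(h)=\frac2{d+2}\int(\operatorname{div}\mathbf g)|h|^{p+1}.$$
Here $\nabla_\perp$ is the angular part of the gradient. If $ih_t+\Delta h+\Omega(r)h+f(h)=0$ and $\phi'=g$, then
$$\frac d{dt}\int\phi|h|^2=2\operatorname{Im}\int g\,\partial_rh\,\bar h,\qquad \frac d{dt}\operatorname{Im}\int g\,\partial_rh\,\bar h=\mathcal V_g(h)-\mathcal N_g(h)+\int g\,\Omega'|h|^2. \tag{1.3}$$
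With bounded smooth weights, such identities hold for $H^1$ solutions by the usual regularization [C].

On a cube $\square$ of side $1/\theta$, the Gagliardo–Nirenberg inequality reads
$$\int_\square|h|^{p+1}\lesssim\Big(\int_\square|h|^2\Big)^{2/d}\int_\square\big(|\nabla h|^2+\theta^2|h|^2\big). \tag{1.4}$$

## 2. A Liouville theorem for the linearized flow

Let $\mathcal L=-\Delta+1-f'(Q)$. For real $h_1,h_2$, radial in case (V),
$$\mathcal L\big(e^{im\vartheta}(h_1+ih_2)\big)=e^{im\vartheta}(L_+h_1+iL_-h_2),$$
where $L_-=-\Delta+m^2r^{-2}+1-R^{p-1}$ and $L_+=L_--(p-1)R^{p-1}$. Put $Z=-\frac i4|y|^2Q$ and $c_0=(Z,i\Lambda Q)=\frac14\|yQ\|_2^2$. Then
$$\mathcal L(iQ)=0,\quad \mathcal L\Lambda Q=-2Q,\quad \mathcal LZ=i\Lambda Q,\quad \mathcal L\nabla Q=0,\quad \mathcal L(iyQ)=-2i\nabla Q. \tag{2.1}$$
In case (V), all terms and conditions involving translations, $\nabla Q$ or $yQ$ are omitted below. Since $Q$ minimizes $E$ at fixed mass,
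$$(\mathcal Lh,h)\ge0\quad\text{for }h\in X,\ h\perp Q. \tag{2.2}$$

**Lemma 2.1.** *There is $\omega_0\in(0,1)$ such that $(\mathcal Lh,h)\ge\omega_0\|h\|_{H^1}^2$ for all $h\in X$ orthogonal to $Q,\ iQ,\ |y|^2Q,\ yQ$.*

*Proof.* The form is a compact perturbation of the squared $H^1$ norm, so it suffices to exclude null vectors. A null vector of (2.2) satisfies $\mathcal Lh\in\mathbb RQ$, so $h\in\mathbb R\Lambda Q+\ker\mathcal L$. We have $\ker L_-=\mathbb RR$, and the orthogonality conditions exclude combinations of $\Lambda Q,iQ,\nabla Q$.

It remains to show that $\ker L_+=0$ in case (V). We use a generalized Pohozaev multiplier, as in [SW]. Suppose $L_+h=0$ and $h\neq0$. Then $h\perp R$ by (2.1). By (2.2), $L_+$ has at most one negative eigenvalue, so $h$ changes sign exactly once. The function $rR^2(h/R)'$ vanishes at $0$ and $\infty$ and has derivative $-2rR^3h$. Hence $h/R$ is strictly monotone.

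A computation gives
$$L_+\partial_r(r^{1/3}R)=jR,\qquad j=\tfrac23r^{-8/3}\big(2m^2-\tfrac29-r^2\big).$$
Pair this with $h$ and with $R$. The boundary terms at the origin are $O(r^{2m-2/3})$ and vanish. Since $L_+R=-2R^3$ and $\int\partial_r(r^{1/3}R)\,R^3r\,dr=0$, we obtain
$$\int_0^\infty jR^2\,(h/R-c)\,r\,dr=0\quad\text{for every }c.$$
Taking $c$ to be the value of $h/R$ at the zero of $j$ gives a contradiction. ∎

Fix $\sigma_0\in(\sqrt{1-\omega_0},1)$ for the rest of the paper. The next lemma extends a one-dimensional positivity argument of [CGP]. For ground states and $\omega>1$, it also follows from Kim's theorem [K].

**Lemma 2.2.** *Let $\omega\ge\omega_0$. Suppose $h_1,h_2$ are real, $e^{im\vartheta}h_j\in X$, $e^{\sigma_0r}h_j\in L^2$, and*
$$L_+h_1=-\omega h_2,\qquad L_-h_2=-\omega h_1 .$$
*Then $h_1=h_2=0$.*

*Proof.* Project on one spherical harmonic, or one parity if $d=1$, and suppose that the resulting ODE solution is nonzero. Up to exponentially decaying coupling terms, $h_1\pm h_2$ solve the equations with operators $-\Delta+m^2r^{-2}+1\pm\omega$. Near infinity, the uncoupled equation with the minus sign has no nonzero solution in $e^{-\sigma_0r}L^2$. The other has a one-dimensional space of such solutions. Iterated variation of constants therefore gives
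$$h_1,\ h_2=(c+o(1))\,r^{-(d-1)/2}e^{-\sqrt{1+\omega}\,r}.$$
If $c=0$, the iteration gives superexponential decay, which is impossible for a nonzero solution of a linear ODE with bounded coefficients. So we may assume $c>0$.

*Nonradial harmonics.* Here $L_\pm\ge0$ by (2.2). Let $a\ge0$ be minimal with $h_1,h_2>0$ on $(a,\infty)$. One of the functions $h_j\mathbf 1_{r>a}$ is in the form domain. Its quadratic form equals $-\omega\int_{r>a}h_1h_2<0$, a contradiction.

*The radial case.* By (2.1) we get successively $h_1\perp R$, $h_2\perp\Lambda R$, and $h_1\perp r^2R$. Set
$$F(r)=\int_r^\infty h_1R\,t^{d-1}dt.$$
Then $F>0$ near infinity and $\int_0^\infty rF\,dr=0$, so $F$ has a largest zero $a>0$. The second equation gives
$$r^{d-1}R^2(h_2/R)'=-\omega F<0\quad\text{on }(a,\infty).$$

The quotient $F/(r^dR^2)$ tends to zero at infinity. Let it attain its maximum $c_1>0$ over $[a,\infty)$ at $a_1>a$. Then $\tilde F=F-c_1r^dR^2$ is nonpositive on $[a_1,\infty)$, is not identically zero, and has a double zero at $a_1$. Hence
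$$\tilde h=-\frac{\tilde F'}{r^{d-1}R}\mathbf 1_{r>a_1}=(h_1+2c_1\Lambda R)\mathbf 1_{r>a_1}$$
is in the form domain and is orthogonal to $R$. On $r>a_1$ we have $L_+\tilde h=-\omega h_2-4c_1R$. Thus, up to the area of the unit sphere,
$$(L_+\tilde h,\tilde h)=\omega\int_{a_1}^\infty\frac{h_2}R\tilde F'\,dr=-\omega\int_{a_1}^\infty\Big(\frac{h_2}R\Big)'\tilde F\,dr<0 .$$
This contradicts (2.2). ∎

Let $Y=\{h\in X:\ h\perp Q,\ iQ,\ |y|^2Q,\ i\Lambda Q,\ yQ,\ i\nabla Q\}$.

**Proposition 2.3.** *Let $\eta\in L^\infty([0,\infty);Y)$. Suppose that $\eta_s+i\mathcal L\eta$ is a combination of $iQ,\Lambda Q,Z,\nabla Q$ with bounded real coefficients, and that*
$$\sup_{S\ge1}\frac1S\int_0^S\|e^{\sigma_0r}\eta(s)\|_2^2\,ds<\infty. \tag{2.3}$$
*Then $\eta=0$.*

*Proof.* Testing against $|y|^2Q$, $i\Lambda Q$, $yQ$ and using (2.1) shows that only the coefficient of $iQ$ can be nonzero. The linear flow preserves $Y\oplus\mathbb RiQ$, fixes $iQ$, and conserves $(\mathcal L\cdot,\cdot)$. By Lemma 2.1 it induces an orthogonal group on the Hilbert space $(Y,(\mathcal L\cdot,\cdot))$, and $\eta$ is an orbit of this group. After mollifying in time, we may assume that $\eta$ is bounded in $H^2$.

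Complexify the group. By the mean ergodic theorem, the eigencomponent of $\eta(0)$ at frequency $\omega$ is $\lim S^{-1}\int_0^Se^{-i\omega s}\eta\,ds$. It lies in $e^{-\sigma_0r}L^2$ by (2.3). Its two components satisfy
$$L_-\eta_2=i\omega\eta_1,\qquad L_+\eta_1=-i\omega\eta_2+cR.$$
If it is nonzero, Lemma 2.1 gives $|\omega|\ge\omega_0$. Lemma 2.2, applied to the real and imaginary parts of $\big(\eta_1,\pm(i\eta_2-cR/\omega)\big)$, gives a contradiction.

So the spectral measure of $\eta(0)$ has no atoms. By Wiener's theorem, the scalar product of $\eta(s)$ with any fixed vector tends to zero in time mean. By (2.3) and the $H^2$ bound, $\eta(s)$ lies in a fixed compact subset of $Y$ for a set of times of positive lower density. Hence $\eta(s_n)\to0$ strongly along some sequence. The norm is conserved, so $\eta=0$. ∎

## 3. Modulation

Assume (1.2), so that $E:=E(u_0)=-\alpha+O(\kappa_0\alpha)<0$. While $u$ is close to the orbit of $Q$, the implicit function theorem gives $C^1$ parameters with
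$$u=\frac{e^{i\gamma}}{\lambda^{d/2}}\,v\Big(\frac{x-\mathbf x}\lambda\Big),\qquad v=Q+bZ+\varepsilon,\qquad \varepsilon\perp iQ,\ |y|^2Q,\ i\Lambda Q,\ yQ. \tag{3.1}$$
The conservation laws give $2(\varepsilon,Q)=\alpha-\|bZ+\varepsilon\|_2^2$ and
$$\alpha+\lambda^2E=c_0b^2+(\mathcal L\varepsilon,\varepsilon)+o\big(b^2+\|\varepsilon\|_{H^1}^2\big).$$
By Lemma 2.1,
$$c_0b^2+\lambda^2|E|+c\|\varepsilon\|_{H^1}^2\le\alpha+o(\alpha). \tag{3.2}$$
Thus (3.1) persists on the whole lifespan.

Let $ds=\lambda^{-2}dt$, $P=Q+bZ$, and $\mathcal T=i\frac{\lambda_s}\lambda\Lambda+i\frac{\mathbf x_s}\lambda\cdot\nabla+\gamma_s-1$. Then
$$i\varepsilon_s+\Delta\varepsilon-\varepsilon+f(P+\varepsilon)-f(P)=\mathcal T\varepsilon+S, \tag{3.3}$$
where
$$S=-ib_sZ+i\Big(\frac{\lambda_s}\lambda+b\Big)\Lambda Q+i\frac{\mathbf x_s}\lambda\cdot\nabla Q+(\gamma_s-1)Q+O\big(|b|(|b|+\mathrm{Mod})\langle y\rangle^Ce^{-|y|}\big)$$
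and $\mathrm{Mod}$ is the sum of the absolute values of the four coefficients. Differentiating the orthogonality conditions gives, for any $\beta\in[0,1]$,
$$\mathrm{Mod}\lesssim\|\varepsilon\|_{\rm loc}+\big(|b|+\|\varepsilon\|_{(\beta)}\big)^{\min(p,2)},\qquad \Big|\frac{\lambda_s}\lambda+b\Big|\lesssim\big(|b|+\|\varepsilon\|_{(\beta)}\big)^{\min(p,2)}. \tag{3.4}$$
The second estimate has no linear term because $(\varepsilon,\mathcal L(i|y|^2Q))=-4(\varepsilon,i\Lambda Q)=0$. Since $\lambda_s/\lambda$ is bounded, $s$ ranges over all of $[0,\infty)$.

Call a time **$\kappa$-good** if
$$b>0,\qquad \|\varepsilon\|_{(b)}\le\kappa b,\qquad \lambda^2|E|\le\kappa b^2 .$$

**Lemma 3.1.** *Given $\kappa>0$, a $\kappa$-good time exists if $\kappa_0$ is small enough.*

*Proof.* Fix a small $\iota>0$, and let $o(\cdot)$ refer to $\kappa_0\to0$. Initially $\lambda=1+o(1)$, while $b$ and the momentum are $o(\sqrt\alpha)$. Put $t_*=\sqrt{c_0/\alpha}$. By (3.2) and (3.4),
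$$|(\lambda^2)_t|\le2t_*^{-1}\sqrt{1-\lambda^2+o(1)},\qquad\text{so}\qquad \lambda^2\ge1-(t/t_*)^2-o(1).$$
Hence the solution exists up to $t_1=(1-\iota)t_*$, with $\lambda$, $\lambda^{-1}$ and $|\mathbf x|$ bounded in terms of $\iota$.

Let $L=\alpha^{-1/4}$ and $g=Lg_0(r/L)$, where $g_0$ is compactly supported, $g_0(r)=r$ on $[0,1]$, and $g_0'\le1$. Expanding (3.1) and using conservation of momentum gives, on $[0,t_1]$,
$$\operatorname{Im}\int g\,\partial_ru\,\bar u=-2c_0b+O(L\alpha)+o(\sqrt\alpha)=-2c_0b+o(\sqrt\alpha).$$
By (1.3), the time derivative of this integral is at most
$$2E+C\int_{r\ge L}\big(L^{-2}|u|^2+|u|^{p+1}\big)=-2\alpha+o(\alpha).$$
Thus $b(t_1)\ge(1-\iota-o(1))\sqrt{\alpha/c_0}$. Now (3.2) gives $\lambda^2|E|+c\|\varepsilon\|_{H^1}^2\le3\iota\alpha$ at $t_1$. Take $\iota\ll\kappa^2$. ∎

## 4. A weighted virial inequality

Call a smooth odd function $\Phi$ **admissible with slope $\sigma>0$** if:

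* $\Phi(\rho)=\sigma\rho$ near $0$, and $\Phi$ is concave and nondecreasing on $[0,\infty)$;
* $\Phi$ equals a constant $\Phi_\infty$ on $[\rho_1,\infty)$, for some $\rho_1<3$;
* $\rho+4\Phi'\Phi''>0$ for $\rho>0$.

For each $\sigma\in(0,\sqrt2)$ there are admissible functions with $\rho_1$ arbitrarily close to $2\sigma$ and $2\Phi_\infty$ arbitrarily close to $\pi\sigma^2$. Indeed, take $\Phi'=j(\rho^2/4)$, where $j^2$ is a smoothing of $(\sigma^2-t)_+$ with $-1<(j^2)'\le0$, and note that
$$2\int_0^{2\sigma}\sqrt{\sigma^2-\rho^2/4}\,d\rho=\pi\sigma^2 .$$

For $0<\beta\le\theta\le1$, define
$$w=\langle\theta r\rangle^{-2}\cosh\frac{2\theta\Phi(\beta r)}\beta,\qquad g=\int_0^rw,\qquad N_\theta(h)=\int\frac w{\langle\theta r\rangle^2}\big(|\nabla h|^2+\theta^2|h|^2\big).$$
We have $|w^{(j)}|\lesssim\theta^jw$ and $g\le r\langle\theta r\rangle^2w$.

**Lemma 4.1.** *For small $\beta$ and $h\in H^1$ supported in $\beta r\le5$,*
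$$\mathcal V_g(h)+\frac{\beta^2}2\int rg|h|^2\ge cN_\theta(h)-C\int_{\theta r\le C}|h|^2,$$
*with constants depending only on $d$ and $\Phi$. If $h$ is supported in the ball where $\Phi(\beta r)=\sigma\beta r$, the second term on the left may be omitted.*

*Proof.* Put $\rho=\beta r$, $\varphi=\frac12\log w$, and $\zeta=\varphi'+\frac{d-1}{2r}$. Completing the square gives
$$2w|\partial_rh|^2-\tfrac12(\Delta\operatorname{div}\mathbf g)|h|^2=2w|\partial_rh+\zeta h|^2+\Big(\varphi''w+\frac{(d-1)(d-3)}{2r^3}g\Big)|h|^2-\operatorname{div}\Big(2w\zeta|h|^2\frac yr\Big).$$
Let $A$ be a large constant. We use this identity for $\theta r\ge2A$, and cut $\zeta$ off so that it vanishes for $\theta r\le A$. On $\theta r\le2A$, both $w$ and $g/r$ are comparable to $1$ and all zero-order coefficients are $O(\theta^2)$. That region therefore obeys the claimed bound.

Now let $A\le\theta r\le5\theta/\beta$. We have $\varphi'\le\theta\Phi'(\rho)$ everywhere, and in this region
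$$\varphi''\ge\theta\beta\Phi''(\rho)+\tfrac12r^{-2}.$$
By admissibility there is $\iota>0$ with $2|\Phi''|(2\Phi'+\iota)\le(1-\iota)\rho$. On $[r-\sqrt A/\theta,r]$, the function $\Phi'(\beta\,\cdot)$ varies by $O(A^{-1/2})$. Hence, for large $A$,
$$\frac gw\ge\int_0^{\sqrt A/\theta}e^{-\theta t(2\Phi'(\rho)+\iota/2)}dt\ge\frac1{\theta(2\Phi'(\rho)+\iota)}.$$
Since $\theta\le1$, it follows that
$$\varphi''w+\tfrac12\beta\rho g\ge\tfrac12r^{-2}w+\tfrac12\iota\beta\rho g .$$

The term $O(g/r^3)$ is absorbed by the right side. Where $\Phi=\sigma\rho$, this is because $g\lesssim w/\theta$; there $\Phi''=0$, so the term $\frac12\beta\rho g$ is not needed. Elsewhere it is because $\rho\gtrsim1$ and $r^{-3}\lesssim\beta^3$.

The integrand is thus bounded below by a multiple of
$$w\big(|\partial_rh+\zeta h|^2+(\theta r)^{-1}|\nabla_\perp h|^2+r^{-2}|h|^2\big).$$
As $|\zeta|\lesssim\theta$, this controls the integrand of $N_\theta$. ∎

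## 5. Steady intervals

Let $0<\kappa\le\tau\ll1$. An interval $I=[s_0,s_1]$ is **$(\kappa,\tau)$-steady** if $s_0$ is $\kappa$-good and, with $\beta=b(s_0)$,
$$|b-\beta|+\|\varepsilon\|_{(\beta)}\le\tau\beta\quad\text{on }I.$$

*Conventions.* From now on $\alpha$ is below a threshold depending only on $d,m$. Constants may depend on auxiliary choices such as $\Phi,\sigma,\delta$, but not on $\beta,\theta,\kappa,\tau$ or the solution. We take $\beta$ small in terms of the auxiliary choices and of $\kappa,\tau$. The symbol $o(\cdot)$ refers to $\beta\to0$, uniformly in the solution.

On a steady interval, (3.4) gives $-\lambda_s/\lambda=\beta(1+O(\tau))$ and $|\mathbf x_s|\lesssim\beta\lambda$. Expanding the energy, with $\eta=bZ+\varepsilon$, gives
$$\lambda^2E=E(v)=-2(\varepsilon,Q)+((\mathcal L-1)\eta,\eta)+O\Big(\int_{|y|\ge\beta^{-1/2}}|\varepsilon|^{p+1}\Big)+o(\beta^2). \tag{5.1}$$
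The integral is $O(\|\nabla\varepsilon\|_2^2)$. In particular, $(\varepsilon,Q)=O(\beta^2)$.

Let $t_1$ be the time corresponding to $s_1$. Define a self-similar frame by
$$\ell^2=\lambda(t_1)^2+2\beta(t_1-t),\qquad z=\frac{x-\mathbf x(t_1)}\ell,\qquad d\tilde s=\frac{dt}{\ell^2},\qquad u=\ell^{-d/2}V(\tilde s,z).$$
Since $(\lambda^2)_t=-2\beta(1+O(\tau))$ and $|\mathbf x_s|\lesssim-\lambda_s$,
$$z=qy+z_0,\qquad q=\lambda/\ell=1+O(\tau),\qquad |z_0|\lesssim1. \tag{5.2}$$
At $s_1$ we have $z=y$. Lengths in $s$ and $\tilde s$ are comparable.

Write $r=|z|$ and $\rho=\beta r$. The function $W=e^{i\beta r^2/4}V$ solves
$$iW_{\tilde s}+\Delta W+\tfrac14\rho^2W+f(W)=0 .$$
For all $L\ge0$,
$$\int_{r\ge L}|\nabla V|^2+\langle\rho\rangle^{-2}|V|^2\lesssim e^{-L}+\beta^2,\qquad \int_{\rho\ge1}|V|^2\lesssim\alpha. \tag{5.3}$$
The radiation is measured by
$$D=\int_{\rho\ge3}|\nabla V|^2+\rho^{-2}|V|^2 .$$
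A **window** is a subinterval of $I$ of $\tilde s$-length $\beta^{-10}$.

**Lemma 5.1.** *Let $\Phi$ be admissible, $\theta\in[\beta,1]$, and $J$ a window with $e^{2\theta\Phi_\infty/\beta}\int_JD\,d\tilde s\le1$. Then*
$$\operatorname{avg}_{\frac14J}\int_{\rho\le4}\langle\theta r\rangle^{-4}e^{2\theta\Phi(\rho)/\beta}\big(|\nabla W|^2+\theta^2|W|^2\big)\le C .$$

*Proof.* Let $\chi(\rho)$ be a cutoff equal to $1$ for $\rho\le4$ and to $0$ for $\rho\ge5$. Put
$$h=\chi W,\qquad \phi=\int_0^rg,\qquad G_\theta=\int\phi|h|^2,\qquad F_\theta=e^{2\theta\Phi_\infty/\beta}D.$$
Apply (1.3) with the weight $\chi^2\phi$. All terms supported in $4\le\rho\le5$ are $O(F_\theta)$; for the nonlinear ones, use (1.4) on unit cubes. Lemma 4.1 gives
$$\tfrac12G_\theta''\ge cN_\theta(h)-\mathcal N_g(h)-C(1+F_\theta).$$

Consider a time at which $G_\theta\le\beta^{-10}$. Tile space by cubes of side $1/\theta$, and let $\xi$ be the value of $\theta r$ at the centre of a cube. Since $\Phi(\rho)\gtrsim\rho$ on $[0,5]$, we have $\phi\gtrsim e^{c\xi}$ on the support of $h$ when $\xi$ is large. Together with (5.3), this gives
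$$\int_\square|h|^2\lesssim e^{-\xi}+\min\big(\beta^2,\beta^{-10}e^{-c\xi}\big)\lesssim e^{-c'\xi}.$$
Also $\operatorname{div}\mathbf g\lesssim\langle\theta r\rangle^2w$. By (1.4), the cubes with $\xi$ above a large constant contribute to $\mathcal N_g(h)$ a small fraction of $N_\theta(h)$. The remaining cubes contribute $O(1)$. Since $N_\theta(h)\gtrsim\beta^6G_\theta$, we conclude that
$$G_\theta\le\beta^{-10}\ \Longrightarrow\ G_\theta''\ge cN_\theta(h)-C(1+F_\theta)\ge\beta^8G_\theta-C(1+F_\theta). \tag{5.4}$$

Now raise the parameter from $\beta$ to its given value, in at most $1/\beta$ steps of size at most $\beta$. The hypothesis $\int_JF_\theta\le1$ holds throughout. Initially $G_\beta\lesssim\beta^{-2}$ on $J$, and each step multiplies the weight by at most a constant.

Suppose $G\le\beta^{-9}$ on an interval $J'\subset J$ before a step. Then (5.4) applies on $J'$ after the step. The maximum principle gives
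$$G_\theta(\tilde s)\le2\beta^{-10}e^{-\beta^4\operatorname{dist}(\tilde s,\partial J')}+C\beta^{-4}\int_Je^{-\beta^4|\tilde s-s'|}(1+F_\theta)\,ds'.$$
The last term is $O(\beta^{-8})$. So the bound $\beta^{-9}$ is recovered after removing length $\beta^{-5}$ from each end of $J'$. The total length removed is $O(\beta^{-6})$.

Thus $G_\theta\le\beta^{-9}$ on $\frac12J$. Integrate (5.4) against a cutoff supported in $\frac12J$ and equal to $1$ on $\frac14J$. This gives $\operatorname{avg}_{\frac14J}N_\theta(h)\le C$. ∎

Taking the largest permitted $\theta$, we obtain for every window
$$\int_{\frac14J}\int_{\rho_1\le\rho\le4}|\nabla W|^2+|W|^2\le\beta^{-15}\Big(\int_JD+e^{-2\Phi_\infty/\beta}\Big). \tag{5.5}$$
If no $\theta$ is permitted, then $\int_JD\gtrsim1$ and (5.5) is immediate from (5.3).

**Proposition 5.2.** *Let $\mu\in\{1,2\}$, and let $\Phi$ be admissible with $\rho_1<2\sqrt\mu$. On a $(\kappa,\tau)$-steady interval, with $b_1=b(s_1)$,*
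$$c_0(b_1-\beta)\big(\mu b_1+(\mu-2)\beta\big)+c\|\varepsilon(s_1)\|_{(\beta)}^2+c\beta\int_ID\,d\tilde s\le C\kappa\beta^2+o(\beta^2)+|I|\,e^{-2\Phi_\infty/\beta}. \tag{5.6}$$

The first term is $c_0(b_1-\beta)^2$ if $\mu=1$, and $2c_0b_1(b_1-\beta)$ if $\mu=2$. One can take $2\Phi_\infty$ arbitrarily close to $\mu\pi$.

*Proof.* **Step 1: the outgoing energy.** Fix $\rho_0\in(\rho_1,2\sqrt\mu)$. Choose a smooth function $n(\rho)>0$ such that:

* $n=\mu-\rho^2/4$ on $[0,\rho_0]$;
* $n=\mu-\rho^2/4+\frac14e^{-2/(\rho-\rho_0)}$ immediately to the right of $\rho_0$;
* $-\rho/2<n'<0$ for $\rho>\rho_0$, and $n=\rho^{-2}$ for large $\rho$.

Put $k=\sqrt{\rho^2+4(n-\mu)}$, $a=(\rho-k)/2$, and $\mathbf a=a\,z/r$. Then $k=0$ on $[0,\rho_0]$, $k=e^{-1/(\rho-\rho_0)}$ just beyond $\rho_0$, and $k'>0$ on $(\rho_0,\infty)$. Also $a^2\lesssim n\approx\langle\rho\rangle^{-2}$. Define
$$K=E(V)+2\operatorname{Im}\int\mathbf a\cdot\nabla V\,\bar V+\int(a^2+n)|V|^2 .$$

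In this proof let $g(r)=k(\beta r)$ and $U=\exp(-\frac i2\int_0^rg)\,W$. Then $K=E(U)+\int n|U|^2$, and
$$iU_{\tilde s}+\Delta U+(\mu-n)U+f(U)=-i\big(\mathbf g\cdot\nabla+\tfrac12\operatorname{div}\mathbf g\big)U .$$
Only the right side changes $K$, and integration by parts gives
$$-K'=\mathcal V_g(U)-\mathcal N_g(U)+\beta\int k|n'||U|^2. \tag{5.7}$$
This identity holds in $H^1$, because $K$ is the sum of $\ell^2E$ and local mass and momentum terms with bounded weights.

**Step 2: almost monotonicity.** The positive terms in (5.7) are
$$\beta\int2k'|\partial_rU|^2+2\frac k\rho|\nabla_\perp U|^2+k|n'||U|^2\ \gtrsim\ \beta\int\min(k,1)\big(|\nabla U|^2+\rho^{-2}|U|^2\big).$$
They control $\beta D$, since $\rho_0<3$.

Let $\iota=|\log\beta|^{-2}$. For $\rho\ge\rho_0+\iota$,
$$|\Delta\operatorname{div}\mathbf g|\lesssim\beta^3\iota^{-6}\min(k,1)\rho^{-2},\qquad \operatorname{div}\mathbf g\lesssim\beta\iota^{-2}\min(k,1).$$
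The first bound shows that the $\Delta\operatorname{div}\mathbf g$ term is absorbed there.

Fix $\rho_2\ge3$ such that $k'$ and $k/\rho$ lie in $[\frac12,2]$ for $\rho\ge\rho_2$. On $\rho_0+\iota\le\rho\le2\rho_2$, the nonlinear term is absorbed by (1.4) on unit cubes, which carry mass $O(\beta^2)$. On $\rho\ge2\rho_2$, a cutoff and the global Gagliardo–Nirenberg inequality bound it by
$$C_{d,m}\,\alpha^{2/d}\beta\int_{\rho\ge\rho_2}|\nabla U|^2+C\beta^3D.$$
This is absorbed too, for $\alpha$ below a threshold independent of $\Phi$.

For $\rho\le\rho_0+\iota$, $k$ and its derivatives are $O(\beta^\infty)$. Therefore
$$K'+c\beta D\le O(\beta^\infty)\int_{\rho_1\le\rho\le4}|\nabla W|^2+|W|^2 .$$
Apart from two end pieces of length $O(\beta^{-10})$, cover $I$ by intervals $\frac14J$, where the windows $J$ have bounded overlap. Integrating and using (5.5) yields
$$K(s_1)-K(s_0)+c\beta\int_ID\le\beta^3+|I|\,e^{-2\Phi_\infty/\beta}. \tag{5.8}$$

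**Step 3: the initial value.** For $\rho\le\rho_0$ we have $2\mathbf a=\beta z$ and $a^2+n=\mu$. At $s_0$, up to errors $O(\kappa\beta^2)+o(\beta^2)$,
$$2\operatorname{Im}\int\mathbf a\cdot\nabla V\,\bar V=-2c_0\beta^2,\qquad \int(a^2+n)|V|^2=\mu\big(M(Q)+2(\varepsilon,Q)+\beta^2\|Z\|_2^2\big).$$
The dilation in (5.2) does not affect these main terms. The translation adds only $O(\beta\|\varepsilon\|_{\rm loc})$. By (5.1), $2(\varepsilon,Q)+\beta^2\|Z\|_2^2=c_0\beta^2$ up to the same errors. Since $E(V)<0$,
$$K(s_0)\le\mu M(Q)+(\mu-2)c_0\beta^2+C\kappa\beta^2+o(\beta^2). \tag{5.9}$$

**Step 4: the final value.** At $s_1$ we have $V=e^{i\gamma}v$ and $K\ge K+(\mu-1)E(v)$. Expand, using (5.1) and $(\mathcal LZ,\varepsilon)=0$:
$$K(s_1)\ge\mu M(Q)+\mu c_0b_1^2-2c_0\beta b_1+\mathcal B(\varepsilon)-C_{d,m}\int_{|y|\ge\beta^{-1/2}}|\varepsilon|^{p+1}-o(\beta^2),$$
where
$$\mathcal B(h)=\int\Big((\mu-1)|\nabla h|^2+|(\nabla+i\mathbf a)h|^2+n|h|^2\Big)-\mu(f'(Q)h,h).$$

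Take a partition $\chi_1^2+\chi_2^2=1$ with $\chi_1=1$ for $|y|\le\frac12\beta^{-1/2}$ and $\chi_1=0$ for $|y|\ge\beta^{-1/2}$. The localization error is $O(\beta^3)$. On the support of $\chi_1$, both $\mathbf a$ and $n-\mu$ are $o(1)$. Hence
$$\mathcal B(\varepsilon)\ge\mu(\mathcal L\chi_1\varepsilon,\chi_1\varepsilon)+\int\Big(|(\nabla+i\mathbf a)\chi_2\varepsilon|^2+n|\chi_2\varepsilon|^2\Big)-o(\beta^2).$$
By Lemma 2.1 and $(\varepsilon,Q)=O(\beta^2)$, the first term is at least $c\|\chi_1\varepsilon\|_{H^1}^2-o(\beta^2)$. Since $\mathbf a$ is a gradient,
$$\int|\chi_2\varepsilon|^{p+1}\le C_{d,m}\,\alpha^{2/d}\int|(\nabla+i\mathbf a)\chi_2\varepsilon|^2,$$
so the nonlinear term is absorbed. Using $a^2\lesssim n\approx\langle\rho\rangle^{-2}$, we obtain
$$K(s_1)\ge\mu M(Q)+\mu c_0b_1^2-2c_0\beta b_1+c\|\varepsilon\|_{(\beta)}^2-o(\beta^2).$$
Together with (5.8) and (5.9), this proves (5.6). ∎

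## 6. Long steady intervals

**Lemma 6.1.** *Let $\sigma>0$ and $\sigma^2<\nu<2$, and let $\tau$ be small in terms of $\sigma,\nu$. If $I$ is steady and $|I|=e^{\nu\pi/\beta}$, then its second half contains an interval $J$ with $|J|\approx\beta^{-10}$ and*
$$\operatorname{avg}_J\int_{|y|\ge L}|\nabla v|^2+\langle\beta y\rangle^{-2}|v|^2\le Ce^{-2\sigma L}\qquad(0\le L\le\beta^{-1/2}). \tag{6.1}$$

*Proof.* Use (5.6) with $\mu=2$ and $2\Phi_\infty>\nu\pi$. It gives $\int_ID\lesssim\beta$.

Now take a different admissible $\Phi$, with slope $\sigma'>\sigma$ and $2\Phi_\infty<\nu\pi$. By the pigeonhole principle, some window in the second half of $I$ has $\int D\le e^{-2\Phi_\infty/\beta}$. Lemma 5.1 applies with $\theta=1$; let $J$ be the middle quarter of this window.

For $L\le\beta^{-1/2}$, the weight in Lemma 5.1 is $\gtrsim\langle L\rangle^{-4}e^{2\sigma'L}$ on $\{r\ge L,\ \rho\le4\}$. The region $\rho\ge4$ is controlled by $D$. Finally, $|z|\ge(1-C\tau)|y|-C$ by (5.2), which gives (6.1) for small $\tau$. ∎

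**Proposition 6.2.** *Let $0<\delta<1-\sigma_0^2$, and let $\tau$ be small in terms of $\delta$. For small $\beta$:*

*(a) No steady interval has length $e^{(1+\delta)\pi/\beta}$.*

*(b) The second half of a steady interval of length $e^{(1-\delta)\pi/\beta}$ contains an $o(1)$-good time.*

*Proof of (a).* Otherwise (6.1) holds with some $\sigma>1$ along a sequence $\beta\to0$. Since $\|v-Q\|_{(\beta)}\lesssim\beta$, we get $\int_{|y|\ge L}|Q|^2\le Ce^{-2\sigma L}$ for every $L$. This contradicts the asymptotics of $R$.

*Proof of (b).* Choose $\sigma_0<\sigma_1<\sigma<\sqrt{1-\delta}$ and take $J$ from Lemma 6.1. Since $\sigma<1$, estimate (6.1) also holds for $\varepsilon$.

**Step 1: a weighted estimate for $\varepsilon$.** Here $r=|y|$. Let $L=|\log\beta|^2$, and let $\chi$ be a radial cutoff equal to $1$ for $r\le L$ and to $0$ for $r\ge L+1$. Put $w=\langle r\rangle^{-2}\cosh(2\sigma_1r)$ and $g=\int_0^rw\lesssim w$. Define
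$$N=\int\langle r\rangle^{-2}w\big(|\nabla(\chi\varepsilon)|^2+|\chi\varepsilon|^2\big),\qquad \mathcal I=\operatorname{Im}\int\chi^2g\,\partial_r\varepsilon\,\bar\varepsilon,$$
$$\mathcal E=e^{2\sigma_1L}\int_{r\ge L-\sqrt d}|\nabla\varepsilon|^2+\langle\beta y\rangle^{-2}|\varepsilon|^2 .$$
By (6.1), $\int_J\mathcal E=O(\beta^\infty)$ and $\operatorname{avg}_J|\mathcal I|\lesssim1$.

Write (3.3) as $i\varepsilon_s+\Delta\varepsilon-\varepsilon+f(\varepsilon)=\mathcal T\varepsilon+F$, where
$$|F|\lesssim|S|+|P|^{p-1}|\varepsilon|+\mathbf 1_{p>2}|P||\varepsilon|^{p-1}.$$
Use (3.4), the exponential decay of $P$, and $\sigma_1<1$. For the last term, which occurs only when $d\le3$, use Sobolev's inequality. For every $\iota>0$ we get
$$\|e^{\sigma_1r}\chi F\|_2^2\le\iota N+C_\iota\|\varepsilon\|_{\rm loc}^2+o(\beta^2).$$

Up to $O(\mathcal E)$, the derivative $\mathcal I_s$ is the sum of four terms:

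* $\mathcal V_g(\chi\varepsilon)\ge cN-C\|\varepsilon\|_{\rm loc}^2$, by the last assertion of Lemma 4.1;
* $-\mathcal N_g(\chi\varepsilon)=O(\beta^{4/d}L^2N)$, by (1.4);
* the contribution of $F$, which is $O(N^{1/2}\|e^{\sigma_1r}\chi F\|_2)$;
* the contribution of $\mathcal T$, which is $O(\beta L^3N)$.

For the last item, the phase contributes nothing. The transport part replaces $\chi^2\mathbf g$ in $\mathcal I$ by a Lie bracket of size $O(\beta Lw)$.

Hence $\mathcal I_s\ge cN-C\|\varepsilon\|_{\rm loc}^2-C\mathcal E-o(\beta^2)$. Integrate against a cutoff in time. The term containing $\mathcal I$ contributes $O(\beta^{10})$ to the average. For $J'=J$ or $J'=\frac12J$, we obtain
$$\operatorname{avg}_{\frac12J'}N\le C\operatorname{avg}_{J'}\|\varepsilon\|_{\rm loc}^2+o(\beta^2). \tag{6.2}$$
In particular, $\operatorname{avg}_{\frac12J}N\lesssim\beta^2$.

**Step 2: compactness.** We claim that $\operatorname{avg}_{\frac12J}\|\varepsilon\|_{\rm loc}^2=o(\beta^2)$. Suppose this fails along a sequence of solutions and intervals with $\beta_n\to0$. Since $\|\varepsilon\|_{\rm loc}\le\beta_n$, we then have $\|\varepsilon\|_{\rm loc}\ge c\beta_n$ on a fixed proportion of $\frac12J$.

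By the Hardy–Littlewood maximal inequality, we can choose such a time $s_n$ with
$$\frac1S\int_{s_n}^{s_n+S}N\,ds\le C\beta_n^2\qquad\text{for }0<S\le c|J|.$$
The functions $\eta_n=\beta_n^{-1}\varepsilon(s_n+\cdot)$ are bounded in $\|\cdot\|_{(\beta_n)}$, and their time derivatives are bounded in $H^{-1}_{\rm loc}$. A subsequence converges in $\|\cdot\|_{\rm loc}$, locally uniformly in time. The limit $\eta$ lies in $L^\infty([0,\infty);X)$ and has $\eta(0)\ne0$. It satisfies (2.3) by Fatou's lemma, and it solves the equation of Proposition 2.3 by (3.3) and (3.4).

The limit inherits the orthogonality conditions (3.1). It is orthogonal to $Q$ by (5.1). Conservation of momentum gives
$$|(\varepsilon,i\nabla Q)|\lesssim\lambda(s)/\lambda(s_0)+\beta^2+\mathcal E^{1/2},$$
and $\lambda(s)/\lambda(s_0)\le e^{-\beta(s-s_0)/2}=O(\beta^\infty)$ on $J$. So $\eta\perp i\nabla Q$ as well. Thus $\eta$ takes values in $Y$, contradicting Proposition 2.3.

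**Step 3: conclusion.** By the claim and (6.2),
$$\operatorname{avg}_{\frac14J}\|\varepsilon\|_{(\beta)}^2\lesssim\operatorname{avg}_{\frac14J}(N+\mathcal E)=o(\beta^2).$$
Also $\lambda^2|E|=O(\beta^\infty)$ on $J$. This proves (b). ∎

## 7. Proof of Theorem 1

**Proposition 7.1.** *For each $\delta\in(0,1-\sigma_0^2)$ there are $0<\kappa<\tau<\delta$ and $\beta_*>0$ with the following property. If $s_0$ is $\kappa$-good and $\beta=b(s_0)\le\beta_*$, then there is a $\kappa$-good time $s_1$ such that $[s_0,s_1]$ is $(\kappa,\tau)$-steady and*
$$b(s_1)\le(1-\tfrac\tau4)\beta,\qquad \tfrac12e^{(1-\delta)\pi/\beta}\le s_1-s_0\le e^{(1+\delta)\pi/\beta},\qquad \int_{[s_0,s_1]}D\,d\tilde s\lesssim\beta .$$
*Moreover, $s_1$ is $o(1)$-good as $\beta\to0$.*

*Proof.* Take $\tau$ as in Proposition 6.2, and then $\kappa\ll\tau^2$. Use (5.6) with $\mu=1$ and $2\Phi_\infty>(1-\delta)\pi$. At the right endpoint of any steady interval of length at most $e^{(1-\delta)\pi/\beta}$, it gives
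$$|b-\beta|+\|\varepsilon\|_{(\beta)}\le C\sqrt\kappa\,\beta.$$
By continuity, the interval of length $e^{(1-\delta)\pi/\beta}$ starting at $s_0$ is $(\kappa,\tau/10)$-steady. By Proposition 6.2(b), its second half contains an $o(1)$-good time, which is $\kappa$-good for small $\beta$.

Repeat the argument from that time, with the new value of $b$. Stop at the first of these good times, $s_1$, at which $|b-\beta|\ge\tau\beta/4$. Up to and including that time, the whole interval starting at $s_0$ is $(\kappa,\tau)$-steady. By Proposition 6.2(a), the process stops before its length reaches $e^{(1+\delta)\pi/\beta}$.

Finally, use (5.6) on $[s_0,s_1]$ with $\mu=2$ and $2\Phi_\infty>(1+\delta)\pi$. It gives $\int D\lesssim\beta$ and $b(s_1)-\beta\le C\kappa\beta<\tau\beta/4$. So the change in $b$ is downward. ∎

### The blow-up law

Fix one value of $\delta$. By Lemma 3.1 and (3.2), Proposition 7.1 applies if $\kappa_0$ is small. Iterating it gives times $s_n\to\infty$ at which $\beta_n=b(s_n)$ decreases geometrically. Hence $b\to0$ and $\|\varepsilon\|_{(b)}\lesssim b$. The times $s_n$ are $o(1)$-good.

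We can therefore restart the iteration at a late time with any smaller $\delta$. For the resulting sequence and $s\in[s_n,s_{n+1}]$, we have $b(s)=(1+O(\delta))\beta_n$ and
$$\tfrac12e^{(1-\delta)\pi/\beta_{n-1}}\le s\le s_0+(n+1)e^{(1+\delta)\pi/\beta_n},\qquad n=O_\delta(|\log\beta_n|).$$
Since $\delta$ is arbitrary, $b(s)\log s\to\pi$. By (3.4),
$$-\frac{\lambda_s}\lambda\sim\frac\pi{\log s},\qquad -\log\lambda\sim\frac{\pi s}{\log s},\qquad \frac d{ds}(\lambda^2\log s)\sim-2\pi\lambda^2 .$$
Thus $T=\int_0^\infty\lambda^2ds<\infty$, $\ 2\pi(T-t)\sim\lambda^2\log s$, and $\log|\log(T-t)|\sim\log s$. This is the stated law.

Since $\nabla v\to\nabla Q$ in $L^2$, we have $\lambda\|\nabla u\|_2\to\|\nabla Q\|_2$. Since $|\mathbf x_s|\lesssim-\lambda_s$, the centre converges to a point $x_*$, with $|\mathbf x-x_*|\lesssim\lambda$.

### Convergence of the remainder

Sum the bounds $\int D\lesssim\beta_n$ for the first fixed $\delta$ and return to the original variables. For $t$ near $T$,
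$$\int_t^T\int_{|x-x_*|\ge C\lambda(t')/b(t')}|\nabla u|^2\,dx\,dt'\lesssim b(t). \tag{7.1}$$

Let $\chi$ be smooth, vanish near $x_*$, and equal $1$ outside a ball. By (7.1) and the Gagliardo–Nirenberg inequality,
$$(i\partial_t+\Delta)(\chi u)=2\nabla\chi\cdot\nabla u+u\Delta\chi-\chi f(u)\in L^1_tL^2_x+L_{t,x}^{(2d+4)/(d+4)}$$
up to time $T$. By Strichartz estimates, $\chi u(t)$ converges in $L^2$.

Let $\tilde u$ be the remainder in Theorem 1. It remains to show that $\tilde u$ does not concentrate at $x_*$. Fix $t$ near $T$ and put $L=C'\lambda(t)/b(t)$, with $C'$ large. Let $\psi$ be a cutoff equal to $1$ on $|x-x_*|\le L$ and to $0$ on $|x-x_*|\ge2L$. Since $\|\varepsilon\|_{(b)}\lesssim b$,
$$\int\psi|u(t)|^2=M(Q)+O(b(t)).$$
By the blow-up law, $\lambda/b$ is comparable to a decreasing function of time. So (7.1) controls the gradient on the support of $\nabla\psi$ at all later times. By (1.3), the variation of $\int\psi|u|^2$ on $[t,T)$ is at most
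$$CL^{-1}\sqrt{(T-t)\,b(t)}\lesssim b(t).$$

As $t'\to T$, we have $\int\psi|u(t')|^2=M(Q)+\int\psi|\tilde u(t')|^2+o(1)$. Hence
$$\limsup_{t'\to T}\int\psi|\tilde u(t')|^2\lesssim b(t),$$
and the right side tends to zero as $t\to T$. Together with the convergence away from $x_*$, this shows that $\tilde u(t)$ is Cauchy in $L^2$. Theorem 1 is proved. ∎

## 8. Proof of Proposition 2

The Spectral Property [MR] asserts in particular that
$$\mathcal L_1=-\Delta+\tfrac p2\,r\partial_r(Q^{p-1})$$
is positive on real functions orthogonal to $Q$, $\Lambda Q$ and $yQ$. These conditions hold for $h=r^8QY_2$, where $Y_2$ is a spherical harmonic of degree two and mean square one.

Put $A=\int r^{14}Q^2$, $B=\int r^{16}Q^2$, and $H=\int r^{16}Q^{p+1}$. The equation for $Q$ and Hardy's inequality give
$$\int|\nabla(r^8Q)|^2=64A-B+H\ge\tfrac14(d-2)^2A.$$
Hence $H\ge\big(\frac14(d-2)^2-64\big)A$. Integrating the potential term by parts,
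$$(\mathcal L_1h,h)=(64+2d)A-B-\Big(\frac{(d+4)(d+16)}{d(d+2)}-1\Big)H .$$
The last bracket exceeds $18/d$. Therefore
$$(\mathcal L_1h,h)\le\Big(82-\frac{5d}2+\frac{1134}d\Big)A<0\qquad\text{for }d\ge44. \qquad ∎$$
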